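\documentclass{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{model}{Model}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Haz}{\mathcal{H}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Hazard Bounds for Anderson Localization:\\ the Bethe Threshold on All Graphs and in High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the eigenfunction correlators of the Anderson model with arbitrary hopping by means of a \emph{Hazard matrix}, in which a hopping amplitude $t$ has a weight of order $|t|\ln(1/|t|)$. Our main result is that the localization criterion found by Abou-Chacra, Thouless and Anderson for the Bethe lattice holds on every graph. If the degrees are at most $K$, the hopping is $g/(K\ln K)$ and the potential has density $f$, then the energies with $4gf(E)<1$ are localized for large $K$. The fractional moment method gives the constant $2e$ in place of $4$. We also show that the criterion is sharp on $\ZZ^d$ as $d\to\infty$: the localization volume converges to $\int f/(1-4gf)$ below the threshold, and diverges above it. As a corollary, localization at large disorder holds for every long-range hopping with $\sum|t|\ln(1/|t|)<\infty$.
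\end{abstract}

\section{Introduction}
A quantum particle in a random potential stays near its starting point when the hopping between sites is weak enough. Anderson \cite{And} discovered this in 1958, and asked how weak the hopping has to be. On a graph of large degree $K$, the relevant scale is $t=g/(K\ln K)$, and the question is to find the critical value of $g$.

On the regular tree, Abou-Chacra, Thouless and Anderson \cite{ATA} predicted that the energy $E$ is localized when $4gf(E)<1$, where $f$ is the density of the potential. Bapst \cite{Bap} confirmed this large degree asymptotics, using the criterion of Aizenman and Warzel \cite{AWtree}. For a class of regular unbounded densities, Aggarwal and Lopatto \cite{AL} then proved that mobility edges separate pure point from absolutely continuous spectrum, near the solutions of $4gf(E)=1$. These proofs rest on the exact recursion for the resolvent of a tree.

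On graphs with cycles, localization is proved by multiscale analysis \cite{FS} or by the fractional moment method of Aizenman and Molchanov \cite{AM}. The best threshold known to us is due to Schenker \cite{Sch}. For the uniform density on $\ZZ^d$, he reached the estimate of Anderson's original paper, which reads $2e\,g\|f\|_\infty<1$ for large $d$. Physicists expect the tree to describe the limit $d\to\infty$ (see \cite{TBT}). To our knowledge, it has remained open whether the tree criterion is valid on $\ZZ^d$ or on general graphs, and whether $4$ is the right constant for the lattice.

In this work, we answer the first question for all graphs, and the second in the limit $d\to\infty$. We measure localization by the \emph{localization volume} $\chi(I)$ of an energy window $I$ (Definition~\ref{def:vol}). Its finiteness implies pure point spectrum and dynamical localization in $I$. Table~\ref{tab} summarizes the results.

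\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|r|c|c|}
\hline
 & Subcritical ($4g\sup_I f<1$) & Supercritical ($4g\sup_I f>1$)\\
\hline\hline
All graphs of degree $\le K$ & $\chi(I)\le\int_I\frac{f}{1-4gf}+o(1)$ & no uniform bound\\
\hline
$\ZZ^d$, $K=2d$ & $\chi(I)\to\int_I\frac{f}{1-4gf}$ & $\chi(I)\to\infty$\\
\hline
\end{tabular}
\caption{Localization volume for $t=g/(K\ln K)$ and $K\to\infty$.}
\label{tab}
\end{table}

The method comes from the work of Lemonnier, Scaman and Vayatis \cite{LSV} on percolation and epidemics. They delete one vertex to obtain a closed inequality for the probabilities of being reached. Each edge enters through an additive \emph{hazard}, a correlation inequality disposes of the cycles, and the spectral radius of the matrix of hazards decides the outcome. They also seed the vertices at a small rate, that is, they add a ghost field, in order to control the clusters.

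We prove an inequality of the same form for the \emph{first} moment of the resolvent. The obstacle is that averaging over one potential produces the divergent integral $\int dv/|v-\zeta|$. Fractional moments avoid it at the price of the constant $2e$. On a tree, the previous site of the path cuts the divergence off at $|v-\zeta|\approx t^2$ \cite{ATA,Bap}, but on a general graph interference along cycles can cancel this effect. We impose the cutoff by a ghost field, here an imaginary potential of order $t^2$ on the neighbors of the deleted vertex. The Ward identity, which replaces the correlation inequality, shows that the ghost costs only $O(t)$ per edge, whatever the cycles are. The other tools are classical: Schur complements, spectral averaging \cite{SW}, Cauchy averaging \cite{Llo}, and eigenfunction correlators \cite{Aiz,AWbook}.

Section~\ref{sec:model} introduces the model and the Hazard matrix, and Section~\ref{sec:bounds} states the upper and lower bounds. Sections~\ref{sec:graphs}, \ref{sec:lattice} and \ref{sec:long} apply them to graphs of bounded degree, to the lattice and to long-range hopping. The theorems are proved in the appendices.

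\section{Random operators, Hazard matrix and localization volume}\label{sec:model}

\subsection{Setup}
We write $\one_x$ for the basis vectors of $\ell^2(\mathcal V)$, $|I|$ for the length of an interval, and $|T|$ for the matrix of absolute values of the entries of $T$. A \emph{window} is a bounded open interval.

\begin{model}[\textbf{Anderson model}]
Let $\mathcal V$ be finite or countable, and let $T=(t_{xy})$ be a Hermitian matrix with zero diagonal and $s:=\sup_x\sum_y|t_{xy}|<\infty$. Let $(V_x)$ be i.i.d.\ with density $f$. The Anderson operator is $H=T+V$ on $\ell^2(\mathcal V)$.
\end{model}

We assume throughout that, for some $M,\kappa>0$,
\begin{equation}\label{eq:D}
f(v)\le\frac{M}{1+v^2/\kappa^2}\quad\text{for all }v,\qquad |t_{xy}|\le\kappa\quad\text{for all }x,y.
\end{equation}
Integrating the first bound gives $1/\kappa\le\pi M$. We set $\tilde f(v)=f(v)\sqrt{1+v^2/\kappa^2}\le M$.

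\begin{remark}\label{rem:M}
If $f(v)\le C/(1+v^2)$, the first bound holds for every $\kappa$ with $M=\|f\|_\infty+C/\kappa^2$. This covers the uniform, Gaussian and Cauchy laws, with $M$ as close to $\|f\|_\infty$ as we wish.
\end{remark}

\subsection{Hazard characteristics of the hopping}
\begin{definition}[\textbf{Hazard matrix and Hazard radius}]
With the convention $0\ln(1/0)=0$, let
\[
\mathcal L_{xy}=|t_{xy}|\ln\frac{\kappa}{|t_{xy}|},\qquad \ell=\sup_x\sum_y\mathcal L_{xy},\qquad \Haz=4M\big(\mathcal L+4|T|\big).
\]
We call $\Haz$ the \emph{Hazard matrix}. The \emph{Hazard radius} $\varrho$ is its spectral radius on $\ell^\infty(\mathcal V)$, with $\varrho=\infty$ if $\ell=\infty$.
\end{definition}
Thus $\varrho\le4M(\ell+4s)$, and $\varrho$ is the largest eigenvalue of $\Haz$ when $\mathcal V$ is finite.

\subsection{Correlators and localization volume}
\begin{definition}[\textbf{Localization volume}]\label{def:vol}
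Let $\mu_{xy}$ be the spectral measure of $H$ for the pair $\one_x,\one_y$. The \emph{eigenfunction correlator} $Q(x,y;I)$ is the total variation $|\mu_{xy}|(I)$. The \emph{localization volume} is
\[
\chi_x(I)=\sum_y\EE\,Q(x,y;I).
\]
\end{definition}
For simple pure point spectrum, $Q(x,y;I)=\sum_{E_j\in I}|\psi_j(x)\psi_j(y)|$. So $\chi_x(I)$ is the counterpart of the mean cluster size in percolation.

\begin{lemma}\label{lem:rage}
If $\chi_x(I)<\infty$ for all $x$, the spectrum of $H$ in $I$ is almost surely pure point.
\end{lemma}
\begin{proof}
We have $\sup_\tau|\langle\one_y,e^{-i\tau H}1_I(H)\one_x\rangle|\le Q(x,y;I)\le1$, and $\sum_yQ(x,y;I)<\infty$ almost surely. Hence the orbit of $1_I(H)\one_x$ is relatively compact. By the RAGE theorem (see \cite{AWbook}), such a vector lies in the pure point subspace.
\end{proof}

\begin{example}[\textbf{Two sites}]
For a single edge with hopping $t>0$, $Q(1,2;\mathbb R)=2t/\sqrt{(V_1-V_2)^2+4t^2}$. Its mean is $(4+o(1))\,t\ln(1/t)\int f^2$ as $t\to0$. Both the logarithm and the constant $4$ of the Hazard matrix already appear here.
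\end{example}

\section{Nonasymptotic bounds on the localization volume}\label{sec:bounds}
We consider two scenarios. In the first the energy is arbitrary, and only the envelope (\ref{eq:D}) is used. In the second the energy lies in a fixed window, and the leading term involves only the density near that window.

\subsection{Worst-case energy}
\begin{theorem}\label{th:all}
If $\varrho<1$, then for every window $I$ and all $x,y$,
\[
\EE\,Q(x,y;I)\le M|I|\sum_{k\ge0}(\Haz^k)_{xy}.
\]
In particular, $\sup_x\chi_x(I)<\infty$ and $H$ almost surely has pure point spectrum.
\end{theorem}

Since $\Haz$ is symmetric, finite systems obey bounds of the same orders as the subcritical influence in \cite{LSV}.

\begin{corollary}
If $\mathcal V$ has $n$ elements and $\varrho<1$, then
\[
\frac1n\sum_x\chi_x(I)\le\frac{M|I|}{1-\varrho},\qquad \max_x\chi_x(I)\le\frac{M|I|\sqrt n}{1-\varrho}.
\]
\end{corollary}

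\subsection{Fixed energy window}
For a window $I$ and $0<\delta\le\kappa$, let
\begin{equation}\label{eq:const}
m=\sup_{\operatorname{dist}(v,I)\le2\delta}\tilde f(v),\qquad b=\frac{\sup_{E\in I}|E|+3\kappa}{\delta},\qquad c_0=16M+2M\ln\frac\kappa\delta .
\end{equation}

\begin{theorem}\label{th:window}
If $\theta:=4m\ell+c_0s+8\pi M^2b\,s\ell<1$, then for every $x$,
\[
\chi_x(I)\le|I|\,\frac{m+2\pi M^2b\,s}{1-\theta}.
\]
If $T$ is supported on the edges of a graph, the vertices at distance at least $r\ge1$ from $x$ contribute at most $\theta^{(r-1)/2}$ times this bound.
\end{theorem}

When the amplitudes are small, $s$ is much smaller than $\ell$, and the condition is essentially $4m\ell<1$.

\subsection{Lower bounds}
The next theorem shows that the constant $4$ and the factor $1/(1-\theta)$ are both asymptotically exact. Let $\chi^{(d)}(I)$ be the localization volume on $\ZZ^d$, with hopping $t=g/(K\ln K)$ between nearest neighbors and $K=2d$.

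\begin{theorem}\label{th:lower}
Let $g>0$, and let $f$ be continuous on the window $I$. Then
\[
\liminf_{d\to\infty}\chi^{(d)}(I)\ge\sum_{k\ge0}\int_If(E)\,\big(4gf(E)\big)^k\,dE.
\]
\end{theorem}

\section{Application to graphs of bounded degree}\label{sec:graphs}
In this section and the next, $g>0$ is fixed and $f(v)\le C/(1+v^2)$. Let $\mathfrak M_K$ be the class of models in which $T$ is supported on the edges of a graph of maximum degree at most $K$, with $|t_{xy}|\le g/(K\ln K)$. The graph may be finite or infinite, and the phases of the amplitudes are arbitrary.

\begin{corollary}[\textbf{The Bethe criterion holds on all graphs}]\label{cor:graphs}
\leavevmode
\begin{enumerate}
\item If $4g\|f\|_\infty<1$ and $K$ is large enough, every model in $\mathfrak M_K$ almost surely has pure point spectrum.
\item Let $f$ be continuous near the closure of the window $I$, with $4g\sup_If<1$. For $K$ large enough, every model in $\mathfrak M_K$ almost surely has pure point spectrum in $I$, and $\sum_{\operatorname{dist}(x,y)\ge r}\EE\,Q(x,y;I)$ decays exponentially in $r$. Moreover,
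\[
\limsup_{K\to\infty}\ \sup_{\mathfrak M_K}\ \sup_x\ \chi_x(I)\le\int_I\frac{f(E)}{1-4gf(E)}\,dE.
\]
\end{enumerate}
\end{corollary}
\begin{proof}
For fixed $\kappa$, we have $s\le g/\ln K\to0$ and $\ell\le g+o(1)$, uniformly over $\mathfrak M_K$. For the first claim, choose $\kappa$ such that $4gM<1$ (Remark~\ref{rem:M}) and apply Theorem~\ref{th:all}.

For the second, take $\kappa$ large and $\delta$ small, so that $m$ is arbitrarily close to $\sup_If$. Then $\theta\le4gm+o(1)<1$. Theorem~\ref{th:window} and Lemma~\ref{lem:rage} give localization, together with $\chi_x(I)\le|I|m/(1-4gm)+o(1)$. Finally, cover $I$ by finitely many short windows with small overlaps, and add these bounds. This gives Riemann sums of the integral.
\end{proof}

On the regular tree, the opposite condition leads to delocalization for the densities treated in \cite{Bap,AL}. To leading order, the tree is therefore the hardest graph of its degree to localize. Our proofs do not use these two papers.

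\section{Application to the high-dimensional lattice}\label{sec:lattice}
Corollary~\ref{cor:graphs} and Theorem~\ref{th:lower} together identify the threshold on $\ZZ^d$.

\begin{corollary}[\textbf{Sharp threshold in high dimension}]
Let $f$ be continuous near the closure of the window $I$. Then
\[
\lim_{d\to\infty}\chi^{(d)}(I)=
\begin{cases}
\displaystyle\int_I\frac{f(E)}{1-4gf(E)}\,dE,&\text{if }4g\sup_If<1,\\[2ex]
+\infty,&\text{if }4g\sup_If>1.
\end{cases}
\]
\end{corollary}

For comparison, take unit hopping and potentials uniform on $[-\lambda,\lambda]$. Schenker \cite{Sch} proves complete localization beyond the large solution of $\lambda=e\,\mu_d\ln\lambda$, where $\mu_d\sim2d$ is the connective constant. This requires $\lambda\ge(e+o(1))\,2d\ln d$. We obtain complete localization for $\lambda\ge(2+\varepsilon)\,2d\ln d$ and large $d$, while the localization volume diverges with $d$ at $\lambda=(2-\varepsilon)\,2d\ln d$. We have not optimized the lower order terms, and the bound of \cite{Sch} remains the better one in low dimensions.

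\section{Application to long-range hopping}\label{sec:long}
\begin{model}[\textbf{Long-range Anderson model}]
Here $\mathcal V=\ZZ^d$ with $d$ fixed, and $t_{xy}=\tau(x-y)/\lambda$, where $\tau(-x)=\overline{\tau(x)}$ and $\tau(0)=0$.
\end{model}
The fractional moment method \cite{AM} requires $\sum_x|\tau(x)|^p<\infty$ for some $p<1$. The Hazard matrix reaches $p=1$, up to one logarithm.

\begin{corollary}
If $\sum_x|\tau(x)|\ln(e+1/|\tau(x)|)<\infty$, then $H$ almost surely has pure point spectrum for all large $\lambda$.
\end{corollary}
\begin{proof}
Both $s$ and $\ell$ are $O(\lambda^{-1}\ln\lambda)$, so Theorem~\ref{th:all} applies.
\end{proof}
An example is $\tau(x)=|x|^{-d}\ln^{-a}(2+|x|)$ with $a>2$, which is not $p$-summable for any $p<1$.

\section{Conclusion}
A first moment inequality with a ghost field extends the Bethe localization criterion to all graphs, and gives the exact limit of the localization volume on $\ZZ^d$. Our lower bound concerns the limit $d\to\infty$. It does not prove that extended states exist in a fixed dimension. Two further questions are whether the tree is exactly extremal at each finite degree, and whether the logarithm in Section~\ref{sec:long} is necessary.

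\appendix

\section{Behavior of the one-site integrals}
\begin{lemma}\label{lem:int}
Let $\Im\zeta\ge\eta$ with $0<\eta\le\kappa$, and let $w(v)=\dfrac{|\zeta+i\kappa|}{\kappa\,|v-\zeta|}$.
\begin{enumerate}
\item[(a)] $\displaystyle\int f(v)\Im\frac1{v-\zeta}\,dv\le\frac{\pi M\kappa}{|\zeta+i\kappa|}\le\pi M$.
\item[(b)] If $0<\delta\le\kappa$ and $\tilde f\le m\le M$ on $[\Re\zeta-\delta,\Re\zeta+\delta]$, then
\[
\int\frac{\tilde f(v)}{|v-\zeta|}\,dv\le2m\ln\frac\kappa\eta+2M\ln\frac\kappa\delta+5M.
\]
The choice $m=M$, $\delta=\kappa$ is always allowed.
\item[(c)] $\displaystyle\int fw\le\pi M+\int\frac{\tilde f(v)}{|v-\zeta|}\,dv$ \ and \ $\displaystyle\int fw^2\le\frac{4\pi M}{\eta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By (\ref{eq:D}), $f$ is at most $\pi M\kappa$ times the Cauchy density of width $\kappa$. The Cauchy average of $1/(v-\zeta)$ is $-1/(\zeta+i\kappa)$.

(b) Put $u=|v-\Re\zeta|$. The region $u\le\delta$ gives at most $2m\operatorname{arsinh}(\kappa/\eta)\le2m\ln(\kappa/\eta)+2M$. The region $\delta<u\le\kappa$ gives at most $2M\ln(\kappa/\delta)$. Since $\int\tilde f^2\le\pi M^2\kappa$, the Cauchy--Schwarz inequality bounds the rest by $\sqrt{2\pi}\,M\le3M$.

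(c) From $|\zeta+i\kappa|\le|v-\zeta|+|v+i\kappa|$ we get
\[
w(v)\le\frac1\kappa+\frac{\sqrt{1+v^2/\kappa^2}}{|v-\zeta|}.
\]
This gives the first bound. Each of the two terms has norm at most $\sqrt{\pi M/\eta}$ in $L^2(f)$, which gives the second.
\end{proof}

\section{Proofs of the upper bounds}

\subsection{Damped resolvents}
Fix an energy $E\in I$ and a target $y\in\mathcal V$. An \emph{environment} $\omega=(\Lambda,F,D)$ consists of a finite set $\Lambda\subset\mathcal V$, a set $F\subset\Lambda$ of \emph{frozen} sites, and a function $D:\Lambda\to(0,\infty)$, all deterministic. Its resolvent is
\[
G=G_\omega=(T_\Lambda+W-E-iD)^{-1},\qquad W_u=\begin{cases}V_u,&u\notin F,\\-i\kappa,&u\in F.\end{cases}
\]
Entries with an index outside $\Lambda$ are zero. We write $\omega\setminus u$ and $\omega[u]$ for the environments in which $u$ is deleted and frozen, respectively, and $\EE_u$ for the average over $V_u$.

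For $u\in\Lambda$, define
\[
\Sigma_u=\sum_{v,v'}t_{uv}G_{\omega\setminus u}(v,v')t_{v'u},\quad
\zeta_u=E+iD_u+\Sigma_u,\quad
\phi_u=1_{\{u=y\}}-\sum_vt_{uv}G_{\omega\setminus u}(v,y).
\]
None of these depends on $W_u$. The Schur complement formulas read
\begin{gather}
G(u,u)=\frac1{W_u-\zeta_u},\qquad G(u,y)=G(u,u)\,\phi_u,\label{eq:s1}\\
G(x,y)=G_{\omega\setminus u}(x,y)+G(x,u)\,\phi_u,\qquad \Sigma_uG(u,u)=-\sum_vt_{uv}G(v,u).\label{eq:s2}
\end{gather}
With $B=D+\kappa1_F$, the Ward identity is $(G-G^*)/2i=G^*BG=GBG^*$. Applied to $\omega\setminus u$, it shows that $\Im\Sigma_u\ge0$. It also follows that, for $x$ frozen,
\begin{equation}\label{eq:ward}
\kappa|G(x,x)|\le1,\qquad \kappa\max\big\{|G(x,u)|^2,|G(u,x)|^2\big\}\le\Im G(u,u).
\end{equation}

We study the quantities
\[
Z_x=\sup_{\omega:\,x\in F}\kappa\,\EE|G_\omega(x,y)|,\qquad
Y_x=\sup_{\omega:\,x\in F,\ D_x\le\kappa}\kappa\,\EE\big[|G_\omega(x,y)|\,1_{\{|\Sigma_x|>\delta\}}\big].
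\]
By (\ref{eq:ward}) and Lemma~\ref{lem:int}(a), $Z_y\le1$ and $Z_x\le\sqrt{\pi M\kappa}$ for all $x$.

\subsection{The cavity inequality}
The next lemma plays the role of the one-vertex inequality of \cite{LSV}.

\begin{lemma}\label{lem:cavity}
For every $x\ne y$, with the constants of (\ref{eq:const}),
\begin{align}
Z_x&\le\sum_u\Haz_{xu}Z_u,\label{eq:c1}\\
Z_x&\le\sum_u\Big[\big(4m\mathcal L_{xu}+c_0|t_{xu}|\big)Z_u+4M\mathcal L_{xu}Y_u\Big].\label{eq:c2}
\end{align}
\end{lemma}
\begin{proof}
Let $x$ be frozen in $\omega$. We may assume that $y\in\Lambda$. Define the ghost field by $\eta_u=|t_{xu}|^2/\kappa$ for $u\notin F$, and $\eta_u=0$ for $u\in F$. Obtain $\omega'$ from $\omega$ by deleting $x$ and replacing $D$ by $D+\eta$. Primes refer to $\omega'$.

Apply $G^{-1}$ to the vector $G'(\cdot,y)$, which vanishes at $x$. The result is
\[
\one_y+\Big(\sum_ut_{xu}G'(u,y)\Big)\one_x+i\sum_u\eta_uG'(u,y)\,\one_u.
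\]
Applying $G$ and evaluating at $x$ gives
\[
G(x,y)=-\sum_u\big(G(x,x)\,t_{xu}+i\eta_uG(x,u)\big)\,G'(u,y).
\]
By (\ref{eq:ward}),
\begin{equation}\label{eq:ghost}
\kappa|G(x,y)|\le\sum_u\Big(|t_{xu}|+\eta_u\sqrt{\kappa\Im G(u,u)}\Big)\,|G'(u,y)|.
\end{equation}
If $u$ is frozen, its term has mean at most $|t_{xu}|Z_u/\kappa\le\pi M|t_{xu}|Z_u$, which is enough for both claims.

Now let $u\notin F$ with $t_{xu}\ne0$. By (\ref{eq:s1}),
\[
|G'(u,y)|=w(V_u)\,X_u,\qquad X_u=\kappa\,|G_{\omega'[u]}(u,y)|,
\]
where $w$ is the function of Lemma~\ref{lem:int} for $\zeta=\zeta'_u$. Neither $X_u$ nor $\zeta'_u$ depends on $V_u$, and $\Im\zeta'_u\ge\eta_u$ with $0<\eta_u\le\kappa$. By the Cauchy--Schwarz inequality and parts (a) and (c) of that lemma, the cost of the ghost field is
\[
\eta_u\sqrt\kappa\;\EE_u\Big[\sqrt{\Im G(u,u)}\;w(V_u)\Big]\le\eta_u\sqrt{\kappa}\,\sqrt{\pi M}\,\sqrt{4\pi M/\eta_u}=2\pi M|t_{xu}|.
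\]
Hence the $\EE_u$-average of the term $u$ in (\ref{eq:ghost}) is at most
\begin{equation}\label{eq:term}
|t_{xu}|\Big(3\pi M+\int\frac{\tilde f(v)}{|v-\zeta'_u|}\,dv\Big)X_u .
\end{equation}
By part (b), the integral is at most $4M\ln(\kappa/|t_{xu}|)+5M$. Since $3\pi+5\le16$ and $\EE X_u\le Z_u$, this proves (\ref{eq:c1}).

For (\ref{eq:c2}) there are three cases. If $D'_u>\kappa$, the integral in (\ref{eq:term}) is at most $5M$. If $|\Sigma'_u|\le\delta$, then $|\Re\zeta'_u-E|\le\delta$, and the integral is at most $4m\ln(\kappa/|t_{xu}|)+2M\ln(\kappa/\delta)+5M$. Otherwise we use the general bound. So (\ref{eq:term}) is at most
\[
\Big(4m\mathcal L_{xu}+c_0|t_{xu}|+4M\mathcal L_{xu}1_{\{D'_u\le\kappa,\ |\Sigma'_u|>\delta\}}\Big)X_u,
\]
and we take expectations.
\end{proof}

The second lemma shows that large self-energies carry little weight when $s$ is small.

\begin{lemma}\label{lem:self}
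$Y\le\mathcal NZ$, where $\mathcal N=\pi Mb\,(s\,\mathrm{Id}+|T|)$.
\end{lemma}
\begin{proof}
Let $x$ be frozen and $D_x\le\kappa$. If $|\Sigma_x|>\delta$, then
\[
|\Sigma_xG(x,x)|\ge\frac{|\Sigma_x|}{|E|+2\kappa+|\Sigma_x|}\ge\frac1b.
\]
By (\ref{eq:s2}), $1_{\{|\Sigma_x|>\delta\}}\le b\sum_v|t_{xv}||G(v,x)|$. It remains to show that, for $v\in\Lambda\setminus\{x\}$,
\begin{equation}\label{eq:three}
\kappa\,\EE\big[|G(x,y)|\,|G(v,x)|\big]\le\pi M(Z_x+Z_v).
\end{equation}
If $v$ is frozen, then $|G(v,x)|\le1/\kappa\le\pi M$ by (\ref{eq:ward}), and we are done. Otherwise, (\ref{eq:s2}) and (\ref{eq:ward}) give
\[
|G(x,y)|\,|G(v,x)|\le|G_{\omega\setminus v}(x,y)|\sqrt{\frac{\Im G(v,v)}\kappa}+|\phi_v|\,\frac{\Im G(v,v)}\kappa .
\]
By Lemma~\ref{lem:int}(a), the $\EE_v$-average of the right side is at most
\[
\sqrt{\pi M/\kappa}\;|G_{\omega\setminus v}(x,y)|+\pi M\frac{|\phi_v|}{|\zeta_v+i\kappa|}\le\pi M\big(|G_{\omega\setminus v}(x,y)|+|G_{\omega[v]}(v,y)|\big).
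\]
This proves (\ref{eq:three}).
\end{proof}

\subsection{Proofs of Theorems~\ref{th:all} and \ref{th:window}}
\begin{lemma}\label{lem:corr}
$\EE\,Q(x,y;I)$ is at most $|I|\sup_{E\in I}MZ_x$, and at most $|I|\sup_{E\in I}(mZ_x+MY_x)$.
\end{lemma}
\begin{proof}
First restrict $H$ to a finite set $\Lambda\ni x,y$, and fix all potentials except $V_x$. Let $\zeta(E)=E+\Sigma(E)$ and $\phi(E)$ be the rational functions $\zeta_x$ and $\phi_x$ for $F=\emptyset$ and $D=0$. The function $\zeta$ is real and increasing between its poles. By (\ref{eq:s1}), for all but finitely many values of $V_x$, the measure $\mu_{xy}$ is carried by the solutions of $\zeta(E)=V_x$, with masses $\phi(E)/\frac{d\zeta}{dE}(E)$. A change of variables gives the spectral averaging formula
\[
\EE_x\,Q_\Lambda(x,y;I)=\int_If(\zeta(E))\,|\phi(E)|\,dE=\int_I\tilde f(\zeta(E))\,\frac{\kappa\,|\phi(E)|}{|\zeta(E)+i\kappa|}\,dE.
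\]
The last fraction is the limit of $\kappa|G_\omega(x,y)|$ for $\omega=(\Lambda,\{x\},\epsilon)$ as $\epsilon\downarrow0$. Moreover, $\tilde f(\zeta)\le M$ and $\tilde f(\zeta)\le m+M1_{\{|\Sigma|>\delta\}}$. Fatou's lemma gives both bounds in finite volume.

As $\Lambda\uparrow\mathcal V$, the operators converge in the strong resolvent sense, so their spectral measures converge vaguely. Total variation on an open set is lower semicontinuous under this convergence. A second use of Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}]
By (\ref{eq:c1}) and $Z_y\le1$, we have $Z\le\one_y+\Haz Z$. Since $Z$ is bounded and $\varrho<1$, iteration gives $Z\le\sum_k\Haz^k\one_y$. We conclude with Lemmas~\ref{lem:corr} and \ref{lem:rage}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:window}]
Let $\mathcal K=4m\mathcal L+c_0|T|+4M\mathcal L\mathcal N$. The row sums of $\mathcal N$ are at most $2\pi Mbs$, so those of $\mathcal K$ are at most $\theta$. By (\ref{eq:c2}) and Lemma~\ref{lem:self}, $Z\le\one_y+\mathcal KZ$. Iterating and applying Lemmas~\ref{lem:self} and \ref{lem:corr}, we get
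\[
\EE\,Q(x,y;I)\le|I|\sum_{k\ge0}\big((m\,\mathrm{Id}+M\mathcal N)\,\mathcal K^k\big)_{xy}.
\]
Summing over $y$ gives the first claim. On a graph, the term $k$ vanishes when $\operatorname{dist}(x,y)>2k+1$, which gives the second.
\end{proof}

\section{Proof of the lower bound}
We prove Theorem~\ref{th:lower}. We may assume that the lower limit is finite, and work along a subsequence that attains it. Then $\chi^{(d)}(I)$ is bounded, and the spectrum in $I$ is almost surely pure point by Lemma~\ref{lem:rage}.

Fix $k\ge0$, a compact interval $J\subset I$ and $\xi\in(0,1)$. Fix $\alpha>0$ with $4Mg\alpha<1$ and $(2k+8)\alpha\le\xi/4$. Constants $C$ may depend on these choices but not on $d$, and $o(1)$ refers to $d\to\infty$. In this appendix, $G(z)=(H-z)^{-1}$.

Let $x_j=e_1+\dots+e_j$, let $\gamma=(x_0,\dots,x_k)$ with $x_0=0$, and let $y=x_k$. The Schur complement onto $\gamma$ is
\[
G_{\gamma\gamma}(z)^{-1}=P(z)-A(z),\qquad P(z)=V_\gamma-z+T_\gamma,
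\]
where $A(z)$ does not depend on the potentials on $\gamma$. We first show that $A$ is small, then compute the contribution of $\gamma$, and finally sum over paths. Set
\[
\beta_{ij}=|i-j|+1_{\{|i-j|\le1\}},\qquad 0\le i,j\le k.
\]

\subsection{The effect of the rest of the lattice}
For $E\in J$, let $\mathcal G_\gamma(E)$ be the event that
\begin{itemize}
\item the limit $A=A(E+i0)$ exists, is real, and satisfies $|A_{ij}|\le K^{\xi/4-\beta_{ij}}$ for all $i,j$;
\item $|V_u-E|>K^{-\xi/4}$ at every vertex $u\notin\gamma$ of the unit cube spanned by $e_1,\dots,e_k$.
\end{itemize}
This event does not depend on the potentials on $\gamma$.

\begin{lemma}\label{lem:good}
$\int_J\PP(\mathcal G_\gamma(E)^c)\,dE=o(1)$.
\end{lemma}
\begin{proof}
The second condition fails with probability $o(1)$, since $f$ is bounded. We treat the first in four steps.

\emph{Step 1: complex energies.} Let $\epsilon=K^{-\alpha}$, $\Im z\ge\epsilon$ and $c=2M\ln(\kappa/\epsilon)+5M$. In any finite volume, Lemma~\ref{lem:int}(b) gives $\EE_u|G(u,u;z)|\le c$. Also $2cKt\to4Mg\alpha<1$. By (\ref{eq:s1}) and induction on the volume, $\sum_v\EE|G(u,v;z)|\le c(1+2cKt)\le2c$. Passing to the limit, on $\ZZ^d$ we have
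\begin{equation}\label{eq:complex}
\sum_v\EE|G(u,v;z)|\le C\ln K.
\end{equation}

\emph{Step 2: symmetry.} If $u$ and $v$ differ in $n\le k+1$ coordinates, the orbit of $u-v$ under the lattice symmetries has at least $\binom dn$ elements. The bound on $\chi^{(d)}(I)$ and (\ref{eq:complex}) therefore give
\[
\EE\,Q(u,v;I)\le CK^{-n},\qquad \EE|G(u,v;z)|\le CK^{-n}\ln K.
\]
Consider the real measure $\nu_{ij}=t\sum_{u\sim x_i,\,u\notin\gamma}\mu_{ux_j}$, of total variation at most $Kt\le1$, and its transform $R_{ij}(z)=\int d\nu_{ij}(E')/(E'-z)$. A neighbor $u=x_i\pm e_l$ with $l>k$ differs from $x_j$ in $|i-j|+1$ coordinates. There are at most $2k$ other neighbors outside $\gamma$, and each differs from $x_j$ in at least $\max(|i-j|-1,1)$ coordinates. Since $t\le C/K$, we obtain, for $\Im z\ge\epsilon$,
\begin{equation}\label{eq:nu}
\EE|\nu_{ij}|(I)\le CK^{-\beta_{ij}},\qquad \EE|R_{ij}(z)|\le CK^{-\beta_{ij}}\ln K.
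\end{equation}

\emph{Step 3: real energies.} We split $\nu_{ij}$ into its parts in $I$ and in $I^c$. The first part is pure point. The transform of a finite real singular measure $\nu$ has real boundary values almost everywhere, and they exceed $a$ in modulus on a set of Lebesgue measure at most $C\|\nu\|/a$ (\cite{Loo}; see also \cite{AWbook}).

For the second part, fix an integer $N\ge(k+2)/\alpha$ and use the identity
\[
\sum_{l=0}^N\frac{(-1)^l\binom Nl}{E'-E-il\epsilon}=\frac{N!\,(-i\epsilon)^N}{\prod_{l=0}^N(E'-E-il\epsilon)}.
\]
For $E\in J$ and $E'\notin I$, the right side is $O(\epsilon^N)$. For $l\ge1$, the integral of the term $l$ against $\nu_{ij}$ over $I^c$ has modulus at most $C(|R_{ij}(E+il\epsilon)|+|\nu_{ij}|(I)/\epsilon)$. By (\ref{eq:nu}),
\[
\EE\,\Big|\int_{I^c}\frac{d\nu_{ij}(E')}{E'-E}\Big|\le CK^{\alpha-\beta_{ij}}.
\]
Combine the two parts using Markov's inequality. Outside a set of $dE\times\PP$-measure $o(1)$, the limit $R=R(E+i0)$ exists, is real, and satisfies $|R_{ij}|\le K^{2\alpha-\beta_{ij}}$. Outside another such set, $|P_{ij}(E)|\le K^{\alpha-|i-j|}$.

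\emph{Step 4: from $R$ to $A$.} The identity $(H-z)G=\mathrm{Id}$, restricted to $\gamma$, reads $PG_{\gamma\gamma}+R=\mathrm{Id}$. Hence $A=-\sum_{p\ge1}R^pP$ whenever $\|R\|<1$. We have $\beta_{ij}\ge\max(1,|i-j|)$ and $\beta_{il}+|l-j|\ge\beta_{ij}$, so
\[
|(R^pP)_{ij}|\le(k+1)^pK^{(2p+1)\alpha-\max(\beta_{ij},p)}.
\]
Summing over $p$ shows that $A(E+i0)$ exists, is real, and satisfies $|A_{ij}|\le CK^{(2k+7)\alpha-\beta_{ij}}\le K^{\xi/4-\beta_{ij}}$.
\end{proof}

\subsection{The contribution of one path}
On $\mathcal G_\gamma(E)$, apply Gaussian elimination to the real symmetric matrix $S=P(E)-A$, removing the indices $k,k-1,\dots,1$ in this order. Let $S^{(j)}$ be the matrix that remains on $\{0,\dots,j\}$. Its last diagonal entry is the pivot $p_j=V_{x_j}-\zeta_j$, where $\zeta_j$ does not depend on $V_{x_0},\dots,V_{x_j}$. Define
\[
\mathcal R_\gamma(E)=\mathcal G_\gamma(E)\cap\big\{K^{-2+\xi}\le|p_j|\le K^{-\xi}\ \text{ for }1\le j\le k\big\}.
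\]
As in (\ref{eq:s1}), write $G(0,y;z)=\phi(z)/(V_0-\zeta(z))$.

\begin{lemma}\label{lem:path}
On $\mathcal R_\gamma(E)$, the limits $\phi=\phi(E+i0)$ and $\zeta(E+i0)=\zeta_0$ exist and are real, and $|\zeta_j-E|\le CK^{-\xi/2}$ for all $j$. Moreover, uniformly in $E\in J$,
\[
\EE\big[|\phi|\,1_{\mathcal R_\gamma(E)}\big]\ge K^{-k}\Big(\big(4(1-\xi)gf(E)\big)^k-o(1)\Big)\,\PP(\mathcal G_\gamma(E)).
\]
\end{lemma}
\begin{proof}
The limits exist and are real because the pivots $p_1,\dots,p_k$ are nonzero. Initially, $|S_{ii'}|\le K^{\xi/4-|i-i'|}$ for $i\ne i'$. Suppose that this bound holds within a factor $2$ when $j$ is eliminated, and that $|p_j|\ge K^{-2+\xi}$. Then the entry $(i,i')$, with $i\le i'<j$, changes by at most
\[
4K^{\xi/2-(2j-i-i')}K^{2-\xi}\le4K^{-\xi/2-(i'-i)}.
\]
By induction, as soon as $p_{j+1},\dots,p_k$ lie in the stated range,
\[
|S^{(j)}_{ii'}|\le2K^{\xi/4-|i-i'|}\ \ (i\ne i'),\qquad S^{(j)}_{i,i+1}=(1+o(1))\,t,\qquad |\zeta_j-E|\le CK^{-\xi/2}.
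\]

Let $\psi_0=1$ and $(S\psi)_j=0$ for $j\ge1$, so that $\phi=\psi_k$. Back substitution gives $p_j\psi_j=-\sum_{i<j}S^{(j)}_{ji}\psi_i$. We claim that $|\psi_j|=(1+o(1))\,t|\psi_{j-1}|/|p_j|$. If this holds for the indices below $j$, then each term with $i\le j-2$ is at most
\[
2K^{\xi/4-(j-i)}\Big(\frac{2K^{-\xi}}t\Big)^{j-1-i}|\psi_{j-1}|\le CK^{-1-3\xi/4}\ln K\,|\psi_{j-1}|=o(t)\,|\psi_{j-1}|.
\]
This proves the claim, and hence $|\phi|=(1+o(1))\prod_{j=1}^kt/|p_j|$.

Now integrate over $V_{x_1},V_{x_2},\dots,V_{x_k}$ in this order. Since $f$ is uniformly continuous near $J$, each integration gives a factor of at least
\[
(f(E)-o(1))_+\;t\int_{K^{-2+\xi}\le|p|\le K^{-\xi}}\frac{dp}{|p|}=(f(E)-o(1))_+\,\frac{4(1-\xi)g}{K}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{th:lower}}
The function $\pi^{-1}\Im G(0,y;E+ih)$ is the Poisson integral of the real measure $\mu_{0y}$. Therefore
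\begin{equation}\label{eq:poisson}
\frac1\pi\int_J|\Im G(0,y;E+ih)|\,dE\le Q(0,y;I)+Ch.
\end{equation}
Fix the potentials other than $V_0$ so that $\mathcal R_\gamma(E)$ holds, and let $z=E+ih$. As $h\downarrow0$,
\[
\int_{|v-\Re\zeta(z)|\le K^{-\xi}}\Im\frac{\phi(z)}{v-\zeta(z)}\,dv=2\Re\phi(z)\,\arctan\frac{K^{-\xi}}{\Im\zeta(z)}\longrightarrow\pi\phi.
\]
For small $h$, we have $f(v)\ge f(E)-o(1)$ on this range of $v$. Hence, on $\mathcal R_\gamma(E)$,
\begin{equation}\label{eq:liminf}
\liminf_{h\downarrow0}\frac1\pi\,\EE_0|\Im G(0,y;E+ih)|\ge(f(E)-o(1))_+\,|\phi|.
\end{equation}

There are $k!$ shortest paths from $0$ to $y$. By symmetry, Lemmas~\ref{lem:good} and \ref{lem:path} and the bound (\ref{eq:liminf}) hold for each of them. The corresponding events $\mathcal R_\gamma(E)$ are disjoint for large $d$. Indeed, on $\mathcal R_\gamma(E)$ the sites $x_1,\dots,x_k$ satisfy $|V_{x_j}-E|\le CK^{-\xi/2}$, while the sites of the cube outside $\gamma$ satisfy $|V_u-E|>K^{-\xi/4}$.

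Take expectations in (\ref{eq:poisson}) and let $h\downarrow0$. Fatou's lemma, (\ref{eq:liminf}) and the two lemmas give
\[
\EE\,Q(0,y;I)\ge\frac{k!}{K^k}\Big(\int_Jf\,\big(4(1-\xi)gf\big)^k\,dE-o(1)\Big).
\]
The orbit of $y$ has $2^k\binom dk=(1-o(1))K^k/k!$ points, and the orbits for different $k$ are disjoint. Summing over $k\le k_0$, we obtain
\[
\liminf_{d\to\infty}\chi^{(d)}(I)\ge\sum_{k\le k_0}\int_Jf\,\big(4(1-\xi)gf\big)^k\,dE.
\]
Letting $\xi\downarrow0$, $J\uparrow I$ and $k_0\to\infty$ completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{ATA} R.~Abou-Chacra, D.~J. Thouless and P.~W. Anderson, \emph{A selfconsistent theory of localization}, J. Phys. C, 6 (1973), pp.~1734--1752.
\bibitem{AL} A.~Aggarwal and P.~Lopatto, \emph{Mobility edge for the Anderson model on the Bethe lattice}, arXiv:2503.08949, 2025.
\bibitem{Aiz} M.~Aizenman, \emph{Localization at weak disorder: some elementary bounds}, Rev. Math. Phys., 6 (1994), pp.~1163--1182.
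\bibitem{AM} M.~Aizenman and S.~Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys., 157 (1993), pp.~245--278.
\bibitem{AWtree} M.~Aizenman and S.~Warzel, \emph{Resonant delocalization for random Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc., 15 (2013), pp.~1167--1222.
\bibitem{AWbook} M.~Aizenman and S.~Warzel, \emph{Random Operators: Disorder Effects on Quantum Spectra and Dynamics}, Graduate Studies in Mathematics 168, AMS, 2015.
\bibitem{And} P.~W. Anderson, \emph{Absence of diffusion in certain random lattices}, Phys. Rev., 109 (1958), pp.~1492--1505.
\bibitem{Bap} V.~Bapst, \emph{The large connectivity limit of the Anderson model on tree graphs}, J. Math. Phys., 55 (2014), 092101.
\bibitem{FS} J.~Fr\"ohlich and T.~Spencer, \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys., 88 (1983), pp.~151--184.
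\bibitem{LSV} R.~Lemonnier, K.~Scaman and N.~Vayatis, \emph{Spectral bounds in random graphs applied to spreading phenomena and percolation}, arXiv:1603.07970, 2016.
\bibitem{Llo} P.~Lloyd, \emph{Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states}, J. Phys. C, 2 (1969), pp.~1717--1725.
\bibitem{Loo} L.~H. Loomis, \emph{A note on the Hilbert transform}, Bull. Amer. Math. Soc., 52 (1946), pp.~1082--1086.
\bibitem{Sch} J.~Schenker, \emph{How large is large? Estimating the critical disorder for the Anderson model}, Lett. Math. Phys., 105 (2015), pp.~1--9.
\bibitem{SW} B.~Simon and T.~Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math., 39 (1986), pp.~75--90.
\bibitem{TBT} E.~Tarquini, G.~Biroli and M.~Tarzia, \emph{Critical properties of the Anderson localization transition and the high-dimensional limit}, Phys. Rev. B, 95 (2017), 094204.
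\end{thebibliography}
\end{document}
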